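\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sc}{{\rm Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Ospin}{\Omega^{\rm spin}}

\begin{document}

\title[Singular metrics with positive scalar curvature]{Singular metrics with positive scalar curvature and $KO$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M^n$, $n\geq 5$, be a closed spin manifold and $S\subset M$ a submanifold or subcomplex of codimension at least three. We show that if $M$ has a uniformly Euclidean metric with positive scalar curvature away from $S$, then the Rosenberg index of $M$ comes from the $KO$-homology of $S$. The converse holds whenever the fundamental group satisfies the Gromov--Lawson--Rosenberg conjecture. For these groups, this solves the existence problem behind Schoen's conjecture for every such pair $(M,S)$. If no nonzero multiple of the index comes from $S$, then every such metric with nonnegative scalar curvature extends smoothly and is Ricci flat. Existence rests on a surgery theorem in bounded geometry, which pushes the index into the singular set.
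\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A central question in Riemannian geometry asks which closed manifolds carry a metric of positive scalar curvature. On a closed connected spin manifold $M^n$ with fundamental group $\pi$, the main obstruction is the Rosenberg index \cite{Ros}
\[
\alpha(M)\in KO_n(C^*\pi).
\]
Here $C^*\pi$ is the maximal real group $C^*$-algebra. This index refines the obstructions of Lichnerowicz and Hitchin. Existence is based on the surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY}.

One says that the \emph{Gromov--Lawson--Rosenberg conjecture} holds for $\pi$ in dimension $n\geq5$ if every such $M^n$ with $\alpha(M)=0$ has a metric of positive scalar curvature. It holds for the trivial group by Stolz \cite{St1}, for free groups, free abelian groups and orientable surface groups (see \cite{RS}), and for finite groups with periodic cohomology \cite{BGS}. It does not hold for all groups \cite{Sch}.

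It is natural to ask how much of this picture survives if the metric may be singular on a small set. A measurable metric $g$ on $M$ is \emph{uniformly Euclidean} if
\[
\Lambda^{-1}\bar g\leq g\leq \Lambda \bar g \quad\text{a.e.}
\]
for a smooth metric $\bar g$ and a constant $\Lambda$. Schoen predicted that singularities of such metrics in codimension three make no difference.

\begin{conj}[{Schoen, see \cite[Conjecture 1.5]{LM}}]\label{conj}
{\rm Let $M$ be a closed manifold with no smooth metric of positive scalar curvature, and $S\subset M$ a closed submanifold of codimension at least $3$. If $g$ is uniformly Euclidean on $M$ and smooth with $\Sc_g\geq0$ on $M\setminus S$, then $g$ extends to a smooth Ricci flat metric.}
\end{conj}

Li--Mantoulidis \cite{LM} proved this in dimension three, and Kazaras \cite{Kaz} obtained partial results in dimension four. Building on Wang--Xie \cite{WX}, Dai--Wang--Wang--Wei \cite{DWWW} proved it on $T^n\#M_0$, for $M_0$ spin or $n\leq7$, under assumptions on the codimension and position of $S$. They used RCD spaces to get the smooth extension. Recently Wang--Wang--Xie \cite{WWX} settled the case of tori, and Bi--Zhu \cite{BZ} ruled out singular metrics of positive scalar curvature on enlargeable spaces. Antonelli--Sz\'ekelyhidi \cite{AS} extended the RCD theorem of \cite{DWWW} to codimension three.

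In the opposite direction, Cecchini--Frenck--Zeidler \cite{CFZ} found counterexamples in dimensions $n\geq8$, with singular sets of codimension at least $8$. They also gave a $KO$-theoretic obstruction for finite $S$. So some obstructions survive and others do not, and the problem is to find the dividing line.

Throughout the paper, $M^n$ is a closed connected spin manifold with classifying map $c:M\to B\pi$, and \emph{$S\subset M$ is a subcomplex of a smooth triangulation with $\dim S\leq n-3$}. Every closed submanifold of codimension at least $3$ is of this form. Let $\mu:KO_n(M)\to KO_n(C^*\pi)$ be $c_*$ followed by the assembly map, so that $\alpha(M)=\mu[M]$. Put
\[
I(S):=\text{image of }\ KO_n(S)\longrightarrow KO_n(M)\overset{\mu}{\longrightarrow}KO_n(C^*\pi).
\]
Our main result says that the singular set absorbs exactly this subgroup.

\begin{thm}\label{thm-main}
Let $n\geq5$, and consider the following statements.
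\begin{enumerate}[$(1)$]
\item $M$ has a uniformly Euclidean metric that is smooth with positive scalar curvature on $M\setminus S$.
\item $\alpha(M)\in I(S)$.
\end{enumerate}
Then $(1)$ implies $(2)$. If the Gromov--Lawson--Rosenberg conjecture holds for $\pi$ in dimension $n$, then $(2)$ implies $(1)$.
\end{thm}

In particular, $(1)$ and $(2)$ are equivalent for all the groups listed above. The answer depends on the position of $S$ and not only on its dimension. For instance, if $S$ is a circle in $K3\times S^1$, then $(1)$ holds exactly when $S$ has winding number $\pm1$.

\begin{rmrk}\label{rmrk-stable}
The hypothesis on $\pi$ cannot be dropped, since the case $S=\emptyset$ is the Gromov--Lawson--Rosenberg conjecture itself. There is, however, a stable version for every group whose real Baum--Connes assembly map is injective. Let $J^8$ be a closed simply connected spin manifold with $\hat A(J)=1$. For such groups, $(2)$ holds if and only if $(1)$ holds for the pair $(M\times J^k,\,S\times\{\rm pt\})$ for some $k$.
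\end{rmrk}

The main ingredient is the following existence theorem, in which $\pi$ is arbitrary.

\begin{thm}\label{thm-existence}
Let $n\geq5$. Suppose that
\[
[M,c]=[N,c_N]+[Z,c\circ f]\quad\text{in }\ \Ospin_n(B\pi),
\]
where $N$ has a smooth metric of positive scalar curvature, $Z$ is any closed spin $n$-manifold, and $f:Z\to S$ is any continuous map. Either of $N$ and $Z$ may be empty. Then $M$ has a uniformly Euclidean metric that is smooth with positive scalar curvature on $M\setminus S$.
\end{thm}

When the obstruction does not vanish, we obtain rigidity. This generalizes the spin case of the main theorem of \cite{DWWW}, and applies also to many manifolds whose Ricci flat metrics are not flat.

\begin{thm}\label{thm-rigidity}
Let $n\geq3$, and let $g$ be uniformly Euclidean on $M$ and smooth with $\Sc_g\geq0$ on $M\setminus S$. If $\alpha(M)\notin I(S)$, then $\Ric_g=0$ on $M\setminus S$. If no nonzero multiple of $\alpha(M)$ lies in $I(S)$, then $g$ extends to a smooth Ricci flat metric on $M$, for a smooth structure that agrees with the given one on $M\setminus S$.
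\end{thm}

\begin{rmrk}
We do not treat non-spin manifolds, or the existence problem in dimension four. We also leave open whether $g$ extends smoothly when the class of $\alpha(M)$ modulo $I(S)$ is nonzero but of finite order.
\end{rmrk}

Let us describe the proofs. For the obstruction, we make $M\setminus S$ complete by a conformal change for which the Dirac operator has a spectral gap. The weighted estimate behind this is a version of the one used by Wang--Wang--Xie \cite{WWX}; see also \cite{BZ}. We then observe that the sign of this operator is a Fredholm module over all of $C(M)$. It has index zero, and it differs from $[M]$ by a class on $S$.

For existence, the examples of \cite{CFZ} use cones over spheres with nonstandard metrics of positive scalar curvature. A general class on $S$ is not of this product form, and the normal spheres may have dimension $2$ or $3$, where such metrics are not available. Instead, we spread the manifold $Z$ along $S$ at every scale. This gives a null-bordism of $M\setminus S$ near $S$ that has bounded geometry after rescaling by the distance to $S$. We do surgery on it with uniform bounds, and then scale back. The idea of pushing an index to infinity in bounded geometry goes back to Block--Weinberger \cite{BW} and Whyte \cite{Wh}. The handle argument adapts the classical one \cite{GL, RS}. A splitting theorem of Conner--Floyd \cite{CF} shows that our construction reaches every class in $KO_n(S)$.

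The paper is organized as follows. Subsection \ref{sub-nbhd} describes the neighborhoods of $S$. Subsection \ref{sub-index} proves the index obstruction, and Subsection \ref{sub-construction} constructs the singular metrics near $S$. Subsection \ref{sub-proofs} contains the proofs of the three theorems and some examples. The surgery theorem in bounded geometry is proved in Appendix \ref{appendix}.

\section{Singular metrics via $KO$-homology}

\subsection{Neighborhoods of the singular set}\label{sub-nbhd}

Fix a smooth metric $\bar g$. We assume $S\neq\emptyset$, since the theorems are classical otherwise. After a barycentric subdivision, $S$ is a full subcomplex. Let $s:M\to[0,1]$ be the simplicial function equal to $0$ at the vertices of $S$ and to $1$ at all other vertices. Then $s$ is Lipschitz and comparable to $\dist(\cdot,S)$. Each point with $0<s<1$ is written uniquely as
\begin{equation}\label{eq-join}
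x=(1-s)a+sb,\qquad a\in S,\quad b\in s^{-1}(1),
\end{equation}
with $a,b$ in a common simplex. We call the segments with fixed $a,b$ \emph{rays}. Every point of $S$ is the end of a ray. On the part of each simplex where $s\leq 3/4$, the barycentric coordinates of $a$ and of $sb$ are Lipschitz functions of $x$.

\begin{lem}\label{lem-r}
There is a smooth function $r$ on $M\setminus S$ with
\[
s/2\leq r\leq 2s,\qquad |\nabla^k r|_{\bar g}\leq C_k r^{1-k}\quad(k\geq1),
\]
such that $\partial r/\partial s\geq1/2$ along the rays in $\{s\leq1/2\}$.
\end{lem}

\begin{proof}
The velocity field $\xi$ of the rays is the image of $b-a$ on each simplex, and the definitions agree on common faces. So $\xi$ is bounded and locally Lipschitz on $\{0<s\leq3/4\}$, with $|\nabla\xi|\leq C/s$ and $\xi(s)=1$ a.e.

Take a Whitney cover of $M\setminus S$ by coordinate balls of radii $\ell_i$ comparable to $s$, with a partition of unity $\phi_i$ satisfying $|\nabla^k\phi_i|\leq C_k\ell_i^{-k}$. Let $s_i$ be the mollification of $s$ at scale $\delta\ell_i$ in the $i$-th chart, and put $r=\sum\phi_is_i$. Then $|s_i-s|\leq C\delta s$. Also $|\xi(s_i)-1|\leq C\delta$ on $\{s\leq1/2\}$, since $\xi$ varies by at most $C\delta$ at the scale of mollification. Hence
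\[
\xi(r)=\sum\phi_i\,\xi(s_i)+\sum\xi(\phi_i)(s_i-s)=1+O(\delta).
\]
Fix $\delta$ small. The bounds on the derivatives follow by scaling.
\end{proof}

Set $\tau=-\log(8r)$, with $\tau=\infty$ on $S$, and
\[
U=\{\tau\geq0\},\qquad Y_t=\{\tau=t\},\qquad Y=Y_0=\partial U.
\]
Then $U\subset\{s\leq1/4\}$ is a compact manifold with boundary, and each ray meets each $Y_t$, $t\geq0$, exactly once. So $U$ deformation retracts to $S$, and $U\setminus S$ to $Y$. By general position, the inclusions $Y\subset U$ and $M\setminus\inter U\subset M$ are bijective on components and induce isomorphisms of fundamental groups. In the metric $e^{2t}\bar g$, the function $\tau$ has bounded derivatives and gradient bounded below near $Y_t$, uniformly in $t$.

\begin{lem}\label{lem-connectivity}
Let $S$ be connected. Give the universal cover $\tilde U$ the metric $e^{2t}\bar g$, and let $\tilde Y_t$ be the preimage of $Y_t$. Every point of $\{\tau\geq t\}$ lies within a distance $C$ of $\tilde Y_t$. For each $\varrho$ there is $\varrho'$ such that:
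\begin{enumerate}[$(1)$]
\item two points of $\tilde Y_t$ at distance at most $\varrho$ in $\tilde U$ are at distance at most $\varrho'$ in $\tilde Y_t$;
\item every loop of length at most $\varrho$ in $\tilde Y_t$ bounds a disc of diameter at most $\varrho'$ in $\tilde Y_t$.
\end{enumerate}
The constants $C$ and $\varrho'$ do not depend on $t\geq0$.
\end{lem}

\begin{proof}
The first claim follows by moving along a ray. In (1), join the two points by a short path in $\tilde U$. In (2), fill the loop by a disc in $\tilde U$ of diameter at most $C(\varrho)$. Such a disc is found in a coordinate chart if the loop is short for $\bar g$. Otherwise $t$ is bounded in terms of $\varrho$, and we use that $\tilde U$ is simply connected and $U$ is compact.

Since $S$ has codimension at least $3$, the path or disc can be perturbed off the preimage of $S$. Project it to $\tilde Y_t$ along the rays. This moves each point by at most $C(\varrho)$. Finally, a ball of bounded radius meets $\tilde Y_t$ in a set covered by boundedly many charts of $\tilde Y_t$ of bounded size. So a connected subset of this set has bounded intrinsic diameter.
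\end{proof}

For a general complex, not every $KO$-homology class is represented by a spin manifold of the same dimension. The next lemma uses that $S$ lies in a spin $n$-manifold.

\begin{lem}\label{lem-CF}
The natural map $\Ospin_n(S)\to KO_n(S)$ is surjective.
\end{lem}

\begin{proof}
Since $U\simeq S$ is a compact spin $n$-manifold, Lefschetz duality identifies this map with the map
\[
MSpin^0(U,Y)\longrightarrow KO^0(U,Y)
\]
induced by the Atiyah--Bott--Shapiro orientation. Conner and Floyd \cite[\S9]{CF} proved that for every finite CW pair $(X,A)$, the map $MSU^0(X,A)\to KO^0(X,A)$ is split surjective. That map factors through $MSpin^0(X,A)$.
\end{proof}

\subsection{Spectral gap and the index obstruction}\label{sub-index}

In this subsection $n\geq3$, and $g$ is uniformly Euclidean on $M$ and smooth on $M\setminus S$, with $\Sc_g\geq0$ and $\Sc_g\not\equiv0$.

\begin{lem}\label{lem-gap}
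There are $\kappa>0$ and a smooth function $w$ on $M\setminus S$, with $C^{-1}r\leq w\leq Cr$, such that the following holds. The Dirac operator $\hat D$ of the complete metric $\hat g=w^{-2}g$, twisted by any flat unitary bundle of Hilbert spaces, satisfies $\|\hat D\psi\|\geq\kappa\|\psi\|$ for all compactly supported smooth $\psi$.
\end{lem}

\begin{proof}
Put $\gamma=\frac{n}{n-1}$ and $\sigma=1/\gamma<1$. Choose a nonzero $\beta\in C_c^\infty(M\setminus S)$ with $0\leq\beta\leq\Sc_g/4$. By \cite{LSW} and the Harnack inequality, the Green's function $\mathcal G(x,y)$ of $-\Delta_g+\beta$ on $M$ is comparable to $d(x,y)^{2-n}$. Define
\[
G(x)=\int_M\mathcal G(x,y)\,r(y)^{-2-\sigma}\,d{\rm vol}_g(y).
\]
As $\dim S\leq n-3$ and $2+\sigma<3$, the integral of $r^{-2-\sigma}$ over any ball of radius $\varrho$ is at most $C\varrho^{n-2-\sigma}$. Split the integral defining $G$ into the ball of radius $\frac12\dist(x,S)$ about $x$ and dyadic annuli. This gives
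\[
C^{-1}r^{-\sigma}\leq G\leq Cr^{-\sigma}.
\]
On $M\setminus S$, the function $G$ is smooth and $-\Delta G+\beta G=r^{-2-\sigma}$. Therefore
\begin{equation}\label{eq-potential}
\frac14\Sc_g-\frac{\gamma}{2}\frac{\Delta G}{G}\ \geq\ \frac\gamma2\,\frac{r^{-2-\sigma}}{G}\ \geq\ C^{-1}r^{-2}.
\end{equation}
Let $w=G^{-\gamma}$, which is comparable to $r$, and let $\eta=d\log G$.

Let $D$ be the twisted Dirac operator of $g$, let $\psi$ be smooth and compactly supported, and put $v=|\psi|$. Pairing the Lichnerowicz formula with $w\psi$, and using $dw=-\gamma w\eta$, we get
\begin{equation}\label{eq-lich}
\int w\Big(|\nabla\psi|^2-\gamma v\langle\eta,dv\rangle+\tfrac14\Sc_g v^2\Big)\leq\int w\Big(|D\psi|^2+\gamma|\eta|\,v\,|D\psi|\Big).
\end{equation}
In any orthonormal frame,
\[
|\nabla_1\psi|\leq|D\psi|+\sqrt{n-1}\,\Big(\sum_{j\geq2}|\nabla_j\psi|^2\Big)^{1/2}.
\]
Taking $e_1$ parallel to $\nabla v$ gives the refined Kato inequality
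\begin{equation}\label{eq-kato}
|\nabla\psi|^2\geq(\gamma-\epsilon)|dv|^2-C_\epsilon|D\psi|^2.
\end{equation}
Integrating the divergence of $wv^2\eta$ gives
\begin{equation}\label{eq-div}
\int w\Big(2v\langle\eta,dv\rangle-(1+\gamma)|\eta|^2v^2+\frac{\Delta G}{G}v^2\Big)=0.
\end{equation}
Subtract $\gamma/2$ times \eqref{eq-div} from \eqref{eq-lich}, and use \eqref{eq-potential}, \eqref{eq-kato} and Young's inequality. We obtain
\begin{multline*}
\int w\Big((\gamma-\epsilon)|dv|^2-2\gamma v\langle\eta,dv\rangle+\Big(\frac{\gamma(1+\gamma)}2-\epsilon\Big)|\eta|^2v^2\Big)\\
+C^{-1}\int wr^{-2}v^2\leq C_\epsilon\int w|D\psi|^2 .
\end{multline*}
Since $\gamma>1$, the first integrand is nonnegative for small $\epsilon$. Hence
\[
\int w^{-1}|\psi|^2\leq C\int w|D\psi|^2.
\]
By conformal covariance, the two integrals are $\|\hat\psi\|^2$ and $\|\hat D\hat\psi\|^2$ in the metric $\hat g$, where $\hat\psi=w^{(n-1)/2}\psi$. The metric $\hat g$ is complete because it is comparable to $r^{-2}\bar g$.
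\end{proof}

\begin{prop}\label{prop-obstruction}
Under the assumptions of this subsection, $\alpha(M)\in I(S)$.
\end{prop}

\begin{proof}
Let $\hat D$ be the $Cl_n$-linear Dirac operator of $\hat g$, acting on the space $\mathcal H$ of $L^2$ spinors. It is essentially self-adjoint. Choose a continuous odd function $\chi$ equal to $1$ on $[\kappa,\infty)$. By Lemma \ref{lem-gap}, $F=\chi(\hat D)$ is an odd self-adjoint involution. We complexify when convenient.

We use the following standard fact, which also holds for $\hat D\otimes1$ on $\mathcal H\otimes A^m$, with $A=C^*\pi$.
\begin{itemize}
\item[$(*)$] If $P$ is a self-adjoint bundle endomorphism tending to zero at infinity, then $\chi(\hat D+P)-\chi(\hat D)$ is compact.
\end{itemize}
Indeed, by Rellich's lemma, the difference of the resolvents at $z$ is compact. Its norm is at most $\|P\|\,|{\rm Im}\,z|^{-2}$. Compactness gives the claim for functions in $C_0(\R)$. The norm bound gives it for
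\[
\frac{x}{\sqrt{1+x^2}}=\frac1\pi\int_0^\infty\sum_{\pm}\big(x\pm i\sqrt{1+\lambda^2}\big)^{-1}d\lambda ,
\]
and $\chi$ differs from this function by an element of $C_0(\R)$.

If $h$ is a smooth real function on all of $M$, then $|dh|_{\hat g}\leq Cr$ tends to zero at infinity. Applying $(*)$ to $e^{-ih}\hat De^{ih}-\hat D$ shows that $[F,e^{ih}]$ is compact. Thus $(\mathcal H,F)$ is a Fredholm module over $C(M)$ and defines a class $[F]\in KO_n(M)$.

Both $[F]$ and $[M]$ restrict to the fundamental class of the spin manifold $M\setminus S$, which does not depend on the metric \cite[Chapters 10 and 11]{HR}. The exact sequence
\[
KO_n(S)\longrightarrow KO_n(M)\longrightarrow KO^{-n}\big(C_0(M\setminus S)\big)
\]
shows that $[M]-[F]$ comes from $KO_n(S)$. It remains to prove that $\mu[F]=0$.

Let $\mathcal L\to M$ be the flat Mishchenko bundle with fiber $A$. Using flat local trivializations and a quadratic partition of unity, write $\mathcal L$ as the image of a smooth projection $p:M\to M_m(A)$ such that $p\circ d$ is the flat connection. Then $\mu[F]$ is the index of $p(F\otimes1)p$.

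The operator $p\hat Dp+(1-p)\hat D(1-p)$ differs from $\hat D\otimes1$ by an endomorphism of norm at most $C|dp|_{\hat g}\leq Cr$. By $(*)$, the operator $p(F\otimes1)p$ agrees modulo compact operators with $\chi(\hat D_{\mathcal L})$, where $\hat D_{\mathcal L}=p\hat Dp$. Apply Lemma \ref{lem-gap} in a faithful representation of $A$. It shows that $\hat D_{\mathcal L}$ has no spectrum in $(-\kappa,\kappa)$. So $\chi(\hat D_{\mathcal L})$ is invertible, and the index vanishes.
\end{proof}

\subsection{Construction of singular metrics}\label{sub-construction}

A Riemannian manifold has \emph{bounded geometry} if its injectivity radius is bounded below and all covariant derivatives of its curvature are bounded. If it has a boundary, we require as usual a collar of fixed width with the corresponding bounds. We allow infinitely many components, which is how we will get constants independent of a parameter.

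A map between such manifolds is \emph{uniform} if each of its derivatives is bounded in normal coordinates. A uniform diffeomorphism is required to have a uniform inverse. A \emph{uniform submanifold} is a coordinate plane in uniform charts of a fixed radius about each of its points. A uniform embedding is a uniform diffeomorphism onto such a submanifold. A \emph{uniform psc metric} is a metric $\hat g$ with $\inf\Sc_{\hat g}>0$ such that $\hat g$, $\hat g^{-1}$ and each covariant derivative of $\hat g$ are bounded with respect to the given metric.

\begin{prop}\label{prop-surgery}
Let $W^{n+1}$, $n\geq5$, be a spin manifold of bounded geometry with boundary $V$. Let $\tilde W\to W$ be a Galois covering with group $\Gamma$, and $\tilde V$ the preimage of $V$. Assume the following.
\begin{enumerate}[\rm(i)]
\item There are a constant $C$ and a $\Gamma$-equivariant map $\tilde q:\tilde W\to\tilde V$, not necessarily continuous and equal to the identity on $\tilde V$, such that
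\[
d_{\tilde W}(x,y)\leq1\ \Longrightarrow\ d_{\tilde V}(\tilde q(x),\tilde q(y))\leq C .
\]
Moreover, the preimage of each unit ball under the induced map $q:W\to V$ is covered by $C$ unit balls.
\item For each $\varrho$ there is $\varrho'$ such that every loop of length at most $\varrho$ in $\tilde V$ bounds a disc of diameter at most $\varrho'$ in $\tilde V$.
\end{enumerate}
Then $V$ has a uniform psc metric.
\end{prop}

The proof is given in the appendix. Here we use it to realize an arbitrary bordism class on $S$.

\begin{lem}\label{lem-model}
Let $n\geq5$, let $S$ be connected, and let $f:Z\to S$ be a map from a closed spin $n$-manifold. There is a closed spin $n$-manifold $M_1\supset U$, with a retraction to $U$, such that $[M_1]=[Z,f]$ in $\Ospin_n(U)$ and $M_1$ has a uniformly Euclidean metric that is smooth with positive scalar curvature on $M_1\setminus S$.
\end{lem}

\begin{proof}
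Put $\Gamma=\pi_1(U)$ and $s_0=1/16$. After a homotopy in $U$, we may take $f$ to be a smooth map into $\{s<s_0/4\}$.

\smallskip
\emph{Step 1: the compact part.}
Consider $(U\sqcup Z)\times[0,1]$, with corners rounded and with its natural map to $U$. It is a spin bordism from $Z$ to $DU\sqcup Z$, where the double $DU$ contains $U=U\times\{1\}$. Attach $1$-handles and $2$-handles to $DU\sqcup Z$, away from $U$, extending the spin structure and the map to $U$. In the usual way, we can make the new boundary $M_1$ connected, with $\pi_1(M_1)\to\Gamma$ an isomorphism. Call the resulting bordism $B$. Thus $\partial B=M_1\sqcup(-Z)$, and $\pi_1(M_1\setminus\inter U)=\Gamma$.

\smallskip
\emph{Step 2: the ends.}
Fix a smooth nondecreasing function $\theta$ on $[0,\infty)$, with $\theta=0$ on $[0,1]$ and $\theta'=1$ on $[2,\infty)$. For each integer $L\geq1$ put $t_L=\theta/L$, and let
\[
X_L=\big(M\times[0,\infty),\ e^{2t_L(u)}\bar g+du^2\big).
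\]
These manifolds have bounded geometry, uniformly in $L$. Below, ``uniform'' always includes independence of $L$. Define
\[
W_L'=\{(x,u)\in X_L:\ \tau(x)\geq t_L(u)\}.
\]
By Lemma \ref{lem-r}, its lateral boundary $\{\tau(x)=t_L(u)\}$ is a uniform hypersurface. Its part with $u\leq1$ is $U\times[0,1]$.

Next we spread $Z$ along $S$. On the set $\{e^{t_L(u)}s(x)\leq s_0\}\subset W'_L$, use \eqref{eq-join} to define
\[
H(x,u)=(1-e^ts)\,a+e^ts\,b\ \in M,\qquad t=t_L(u),
\]
with $H(x,u)=x$ for $x\in S$. Because $s$, $a$ and $sb$ are Lipschitz in $x$, the derivative of $H$ in $x$ is at most $Ce^t$ with respect to $\bar g$. Its derivative in $u$ is bounded. So $H$ is locally Lipschitz on $X_L$, with a constant independent of $L$. Also $s\circ H=e^ts$, and $H(x,u)=x$ for $u\leq1$.

On the set $\{e^ts<3s_0/4\}$, mollify $H$ to a uniform map $H'$ that is $C^0$-close to $H$. By Lemma \ref{lem-uniform}(1), perturb
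\[
(x,u,z)\longmapsto\big(H'(x,u),f(z)\big)\in M\times M
\]
so that it is uniformly transverse to the diagonal. No change is needed for $u\leq1/2$, where the map is already smooth and transverse. Let $W''_L\subset X_L\times Z$ be the preimage of the diagonal. For small perturbations it lies in $\{e^ts<s_0/2\}$. Hence it is a closed uniform submanifold of dimension $n+1$. Its part with $u\leq1/2$ is ${\rm graph}(f)\times[0,1/2]$. Its normal bundle is a pullback of $TM$, so it has a spin structure that restricts to the given one on $Z$.

Glue $W'_L$ to $B$ along $U\subset M_1$, and glue $W_L''$ to $B$ along $Z$. Round the corner in a way independent of $L$. The result is a spin manifold $W_L$ with boundary
\[
V_L=(M_1\setminus\inter U)\ \cup_Y\ \{(x,u):\tau(x)=t_L(u)\}.
\]
The map $B\to U$ extends over $W_L$ by the coordinate $x$. Let $\tilde W_L$ be the pullback of the universal cover of $U$. The disjoint union $W=\bigsqcup_LW_L$ has bounded geometry.

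\smallskip
\emph{Step 3: the hypotheses of Proposition \ref{prop-surgery}.}
On the end of $V_L$, the vector field $\partial_u+t_L'\nabla\tau/|\nabla\tau|^2$ is tangent to $V_L$ and uniform. Its flow identifies each slab $|u-u_0|\leq\varrho$ with the product of an interval and $(Y_t,e^{2t}\bar g)$, where $t=t_L(u_0)$. The distortion depends only on $\varrho$.

For loops of length at most $\varrho$ in the end of $\tilde V_L$, condition (ii) now follows from Lemma \ref{lem-connectivity}(2). Any other such loop lies over the compact part of $V_L$ obtained by truncating at $u=\varrho+1$. This part has fundamental group $\Gamma$, and is bi-Lipschitz to a fixed compact manifold, uniformly in $L$. So (ii) holds there as well.

For a point of $\tilde W_L$ over $W_L'$ or $W_L''$, with coordinates $x\in\tilde U$ and $u$, let $\tilde q$ be $(x',u)$, where $x'$ is a point of $\tilde Y_{t_L(u)}$ nearest to $x$. Make these choices equivariantly. Over $B$, let $\tilde q$ be any equivariant map that is the identity on $\tilde V_L$ and takes a bounded fundamental domain to a bounded set, chosen independently of $L$.

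By Lemma \ref{lem-connectivity}, the point $(x',u)$ is at bounded distance from $(x,u)$. The first part of (i) then follows from Lemma \ref{lem-connectivity}(1), the flow above, and the compactness of $B$. Outside $B$, the preimage under $q$ of a unit ball lies in a ball of bounded radius in $X_L$ or in $X_L\times Z$. As $W'_L$ and $W''_L$ are uniform submanifolds, the second part of (i) follows.

\smallskip
\emph{Step 4: scaling back.}
Proposition \ref{prop-surgery} gives metrics $\hat g_L$ on $V_L$ with $\Sc\geq\kappa>0$, where $\kappa$ and all the bounds on $\hat g_L$ are independent of $L$. Extend $t_L$ by zero to all of $V_L$. Its first and second derivatives are $O(1/L)$. Hence $g=e^{-2t_L}\hat g_L$ satisfies
\begin{align*}
\Sc_g&=e^{2t_L}\Big(\Sc_{\hat g_L}+2(n-1)\Delta_{\hat g_L}t_L-(n-1)(n-2)|dt_L|_{\hat g_L}^2\Big)\\
&\geq e^{2t_L}(\kappa-C/L).
\end{align*}
Fix $L$ so large that this is positive.

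Using the gradient flow of $\tau$, choose a diffeomorphism $V_L\cong M_1\setminus S$ equal to $(x,u)\mapsto x$ for large $u$. There the metric induced from $X_L$ is $e^{2\tau}\bar g+L^2d\tau^2$. So near $S$ the metric $g$ is comparable to
\[
\bar g+L^2e^{-2\tau}d\tau^2=\bar g+64L^2dr^2 .
\]
Since $|dr|_{\bar g}$ is bounded, $g$ is uniformly Euclidean on $M_1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm-main}, \ref{thm-existence} and \ref{thm-rigidity}}\label{sub-proofs}

We need the classical bordism theorem \cite{GL,RS} in its relative form. Let $V'$ and $V$ be compact spin $n$-manifolds with the same boundary, with $n\geq5$ and $V$ connected. Suppose they are spin bordant over $B\pi_1(V)$, relative to the boundary. Then $V$ is obtained from $V'$ by interior surgeries of codimension at least $3$. So a metric of positive scalar curvature on $V'$ yields one on $V$ that is unchanged near the boundary. The handle argument in the appendix, with finitely many handles, also proves this.

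\begin{proof}[Proof of Theorem \ref{thm-existence}]
Apply Lemma \ref{lem-model} to each component of $S$, and let $M_1\supset U$ be the disjoint union of the resulting manifolds. Then $[M]=[N]+[M_1]$ in $\Ospin_n(B\pi)$. Put
\[
V=M\setminus\inter U,\qquad V'=(M_1\setminus\inter U)\sqcup N .
\]
Attaching $U\times[0,1]$ along the two copies of $U$ gives a bordism over $B\pi$ from $M\sqcup(-M_1)\sqcup(-N)$ to $V\cup_Y(-V')$. The latter therefore bounds over $B\pi$. In other words, $V'$ and $V$ are bordant relative to $Y$.

The manifold $V$ is connected with fundamental group $\pi$, and $V'$ has a smooth metric of positive scalar curvature. The bordism theorem gives such a metric on $V$ that agrees near $Y$ with the metric of $M_1$. Extend it over $U$ by the metric of $M_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Proposition \ref{prop-obstruction} shows that (1) implies (2). Assume (2). By Lemma \ref{lem-CF}, there is a closed spin manifold $Z$ with a map $f:Z\to S$ such that $[M,c]-[Z,c\circ f]$ has index zero. After surgery, this difference is represented by a connected manifold $N$ whose map to $B\pi$ is an isomorphism on fundamental groups. Then $\alpha(N)=0$. If the Gromov--Lawson--Rosenberg conjecture holds for $\pi$, then $N$ has positive scalar curvature. Theorem \ref{thm-existence} gives (1).
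\end{proof}

Remark \ref{rmrk-stable} is proved in the same way. Multiplication by $J$ induces Bott periodicity, so Proposition \ref{prop-obstruction} gives one direction. For the other, Stolz's stable theorem (see \cite{St2,RS}) says that if the Baum--Connes map is injective and $\alpha(N)=0$, then some $N\times J^k$ has positive scalar curvature. Apply Theorem \ref{thm-existence} to $M\times J^k$, with the map $Z\times J^k\to S\times\{\rm pt\}$.

\begin{proof}[Proof of Theorem \ref{thm-rigidity}]
If $\Ric_g$ does not vanish on $M\setminus S$, then $M$ has a uniformly Euclidean metric that is smooth with positive scalar curvature on $M\setminus S$. This is the singular version of Kazdan's deformation argument, see \cite[Theorem 2.2]{WWX}. Proposition \ref{prop-obstruction} then gives $\alpha(M)\in I(S)$. This proves the first assertion.

For the second, we know that $\Ric_g=0$ on $M\setminus S$. Antonelli--Sz\'ekelyhidi \cite{AS} proved that lower Ricci bounds for uniformly Euclidean metrics extend in the RCD sense across sets of codimension greater than $3-\frac1{n-1}$; for codimension at least $4$ see \cite{DWWW}. So $M$, viewed as the metric completion of $(M\setminus S,g)$, is an ${\rm RCD}(0,n)$ space.

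Let $\Sigma\subset S$ be the set of points with no neighborhood isometric to an open subset of a smooth Riemannian manifold. Suppose $\Sigma\neq\emptyset$.

By \cite{MW}, the universal cover of $M$ splits isometrically as $\R^j\times X$ with $X$ compact. The group $\pi$ preserves the splitting and acts properly and cocompactly on $\R^j$. By Bieberbach's theorem, it contains a subgroup $\Z^j$ of finite index that acts on $\R^j$ as a lattice of translations. The isometry group of $X$ is a compact Lie group \cite{GS}. After passing to a further subgroup of finite index, $\Z^j$ therefore acts on $X$ through a torus. Its action then extends to an isometric action of $\R^j$ on $\R^j\times X$.

This action preserves the preimage of $\Sigma$. An orbit in that preimage descends to a map $T^j\to\Sigma\subset S$ that induces the inclusion $\Z^j\subset\pi$. Since $B\Z^j\to B\pi$ is a finite covering, it is surjective on rational homology. Hence
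\[
KO_n(S)\otimes\Q\longrightarrow KO_n(B\pi)\otimes\Q
\]
is surjective. So a nonzero multiple of $\alpha(M)$ lies in $I(S)$, contrary to the hypothesis.

Thus $\Sigma=\emptyset$. By the Myers--Steenrod theorem, the local isometries define a smooth structure on $M$ that agrees with the given one off $S$. In this structure $g$ is smooth, and it is Ricci flat by continuity.
\end{proof}

We close this section with three examples.

\medskip
{\bf Example 1}: Let $M=K3\times S^1$, and let $S$ be a disjoint union of circles with winding numbers $d_1,\dots,d_m$. The group $KO_5(C^*\Z)\cong KO_4\cong\Z$ is generated by $\alpha(M)$, and $I(S)$ is generated by $\gcd(d_i)\,\alpha(M)$. So a uniformly Euclidean metric with positive scalar curvature off $S$ exists if and only if $\gcd(d_i)=1$. If all $d_i$ vanish, the full conclusion of Conjecture \ref{conj} holds.

\medskip
{\bf Example 2}: Let $n\geq5$, and suppose there is a map $f:M\to S$ with $c\circ f\simeq c$. Then Theorem \ref{thm-existence} applies with $Z=M$ and $N=\emptyset$. This covers every $M$ for which $B\pi$ is a complex of dimension at most two, with $S$ the $2$-skeleton of $M$. It also covers every product $X\times P$ of closed spin manifolds with $X$ simply connected and $\dim X\geq3$, taking $S=\{\rm pt\}\times P$. If $P=T^k$ and $\alpha(X)\neq0$, then $k$ is the least possible dimension of a singular set, by Theorem \ref{thm-main}.

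\medskip
{\bf Example 3}: Suppose there are a map $\Phi:M\to T^k$ and a class $y\in H^*(T^k;\Q)$ such that $\Phi^*y$ vanishes on $S$ and
\[
\big\langle\hat A(M)\cup\Phi^*y,[M]\big\rangle\neq0.
\]
Map $KO_n(C^*\pi)$ to $KO_n(C^*\Z^k)\cong KO_n(T^k)$ and apply the Pontryagin character. This shows that no nonzero multiple of $\alpha(M)$ lies in $I(S)$. So the conclusion of Conjecture \ref{conj} holds for $(M,S)$. This applies to $T^n\#M_0$ with $M_0$ spin and $S$ arbitrary. It also applies to $X\times T^k$ with $\hat A(X)\neq0$, whenever $H_k(S;\Q)\to H_k(T^k;\Q)$ is zero.

\appendix
\section{Proof of Proposition \ref{prop-surgery}}\label{appendix}

The proof uses general position, isotopy extension and the Gromov--Lawson construction, and we first record uniform versions of these. A family of maps $e_\alpha:A\to X$ from a fixed compact manifold is called \emph{uniform} if the derivatives are bounded independently of $\alpha$ and each unit ball of $X$ meets a bounded number of the images. An isotopy is uniform if it is a uniform map, jointly in space and time, through uniform embeddings with fixed bounds.

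\begin{lem}\label{lem-uniform}
Let $X$ have bounded geometry.
\begin{enumerate}[$(1)$]
\item Let $Q$ be a closed submanifold of a closed manifold $P$. A uniform map $X\to P$ has arbitrarily small uniform perturbations that are \emph{uniformly transverse} to $Q$. This means that, for some $\epsilon>0$, at every point mapped $\epsilon$-close to $Q$ the normal component of the differential has a right inverse of norm at most $1/\epsilon$. Likewise, a uniform function can be perturbed so that its differential is uniformly transverse to the zero section. No change is needed on a set if the condition already holds on a neighborhood of it of fixed width.
\item If $2\dim A<\dim X$, a uniform family $e_\alpha:A\to X$ can be perturbed to a uniform embedding of $\bigsqcup_\alpha A$. If $2\dim A+1<\dim X$, a uniform family of homotopies between two uniform embeddings can be perturbed, relative to its ends, to a uniform isotopy. Any uniform embedding of $\bigsqcup_\alpha A$ can be moved by a uniform isotopy to a positive distance from a given uniform submanifold of dimension less than $\dim X-\dim A$.
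\item Uniform isotopies extend to uniform ambient isotopies. Two uniform thickenings of a uniformly embedded family of spheres are uniformly isotopic if they induce homotopic framings.
\item A uniform family of loops that bound discs of bounded diameter has a uniform family of null-homotopies.
\item If $X^n$ has a uniform psc metric, then so does the result of surgery along a uniform embedding of $\bigsqcup_\alpha S^k\times D^{n-k}$ with $n-k\geq3$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Cheeger--Gromov and Arzel\`a--Ascoli theorems, the restrictions of uniform data to balls of a fixed radius form a $C^\infty$-precompact family. Suppose that for each member of the closure of this family we can make a choice satisfying a $C^\infty$-open condition. Each choice then works for all nearby data. So finitely many choices suffice, and they obey uniform bounds. We call this the \emph{finite choice principle}. It gives (4) at once.

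For (1), cover $X$ by charts of a fixed size whose concentric halves still cover. Divide them into finitely many classes, so that charts in one class are disjoint, and treat the classes in turn. In each chart of the current class, add a cutoff function times a small constant vector in coordinates adapted to $Q$. In the case of a function, add a cutoff function times a small linear function. Fix a bound on the size of these terms so small that the uniform transversality achieved for the earlier classes survives. By Sard's theorem, some choice within this bound gives transversality on the closed half chart. The finite choice principle makes it uniform. This coloring argument is familiar from \cite{Don}.

For (2), divide the indices $\alpha$ into finitely many classes, so that the images in one class are far apart. Treat the classes in turn. By ordinary general position, perturb each map to an embedding disjoint from the boundedly many nearby images already treated. For homotopies, require this at each time, and keep the maps fixed near the ends. For the last assertion, require disjointness from the given submanifold. These are open conditions, so the finite choice principle applies.

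For (3), extend the velocity field of the isotopy using a tubular neighborhood of fixed radius, and integrate it. A uniform thickening is uniformly isotopic, by shrinking the discs, to the one given by exponentiating its framing. Homotopic framings are uniformly homotopic by the finite choice principle.

For (5), the induced metrics on $S^k\times D^{n-k}$ form a precompact family, and every $h$ in its closure has positive scalar curvature. The construction of \cite{GL} gives a metric $h'$ of positive scalar curvature on the surgered piece that agrees with $h$ on a boundary collar. Let $\phi$ be a cutoff function supported in this collar and equal to $1$ near the boundary. Then $h'+\phi(h_1-h)$ has the same properties for every $h_1$ near $h$. Now apply the finite choice principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-surgery}]
By a \emph{round} of $j$-handles we mean a family of $j$-handles attached along one uniform embedding. The resulting bordism, and its new boundary level, have bounded geometry in a natural way. By Lemma \ref{lem-uniform}(3), a uniform isotopy of the attaching maps changes the result only by a uniform diffeomorphism.

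\smallskip
\emph{Step 1: a uniform handle decomposition.}
Take a bounded uniform function on $W$ that equals the collar coordinate near $V$ and is bounded below by a positive constant elsewhere. By Lemma \ref{lem-uniform}(1), perturb it so that its differential is uniformly transverse to the zero section. The critical points are then uniformly separated and have uniform Morse charts of a fixed radius. Outside smaller such charts, the gradient is bounded below.

By adding small bump functions, move each critical value of index $j$ into $\delta(\Z+\frac{j}{n+2})$, for a small fixed $\delta$. This creates no new critical points. There are now finitely many critical values, each with a single index. The flow of a uniform gradient-like field shows that $W$ is obtained from $V\times[0,1]$ by finitely many rounds of handles, up to uniform diffeomorphism.

Suppose a round of index $j'$ directly follows a round of index $j\geq j'$. The attaching spheres of the later round and the belt spheres of the earlier one have dimensions adding up to $(j'-1)+(n-j)<n$. By Lemma \ref{lem-uniform}(2), we can move them a positive distance apart. Then shrink the later attaching regions and push them radially off the earlier handles. So the two rounds can be interchanged, or merged if $j=j'$. Thus we may assume there is one round of each index, in increasing order.

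Let $W_2$ be the union of $V\times[0,1]$ and the handles of index at most $2$, and let $V_2$ be its upper boundary. Turn the remaining handles upside down. They build $V_2$ from the empty manifold by rounds of handles of index at most $n-2$. The $0$-handles give round spheres, and the others give surgeries of codimension at least $3$. By Lemma \ref{lem-uniform}(5), $V_2$ has a uniform psc metric.

We now cancel the handles of $W_2$ by attaching new ones. Each new round can be made disjoint from the later attaching regions by Lemma \ref{lem-uniform}(2), as all spheres concerned have dimension at most one. So its effect on $V_2$ is a surgery of codimension at least $n-1$, and $V_2$ keeps a uniform psc metric. We will extend the spin structure and the $\Gamma$-covering over the new handles.

\smallskip
\emph{Step 2: the $0$-handles.}
For each $0$-handle, with center $x$, attach an oriented $1$-handle joining it to a point of $V\times\{1\}$ near $q(x)$. By the second part of (i), the points $q(x)$ form a uniform family. So Lemma \ref{lem-uniform}(2) makes this a round of handles. Extend the covering so that the lifted handle joins a lift $\tilde x$ to a point near $\tilde q(\tilde x)$. Then $\tilde q$ extends over the new handles and still satisfies the first part of (i).

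The pairs of handles cancel in disjoint balls of a fixed size, each by the same standard model. So we may assume that $W_2$ has no $0$-handles.

\smallskip
\emph{Step 3: the $1$-handles.}
By the first part of (i), the two feet of a lifted $1$-handle are joined in $\tilde V$ by a path of bounded length. Project these paths to $V$. By Lemma \ref{lem-uniform}(2) and (3), slide the second foot of each handle along its path into a small ball about the first foot, and put the attaching discs in standard position.

The level above the $1$-handles is now the connected sum of $V$ with copies of $S^1\times S^{n-1}$, formed in a standard way in disjoint balls of a fixed size. By the choice of the paths, each circle $S^1\times\{\rm pt\}$ lifts to a closed loop in the covering. Attach a $2$-handle along it, using that one of the two standard framings over which the spin structure extends. The covering extends too. These handles cancel the $1$-handles by one of two standard models. So we may assume that $W_2$ has only $2$-handles.

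\smallskip
\emph{Step 4: the $2$-handles.}
Since the covering extends over the $2$-handles, their attaching circles lift to closed loops of bounded length in $\tilde V$. By (ii) and Lemma \ref{lem-uniform}(4), they have a uniform family of null-homotopies in $V$. By Lemma \ref{lem-uniform}(2), they are uniformly isotopic to standard circles in disjoint balls of a fixed size.

Such a circle has two framings up to homotopy and reflection. One of them would produce a summand equal to the nontrivial $S^{n-2}$-bundle over $S^2$, which is impossible because $W_2$ is spin. So, by Lemma \ref{lem-uniform}(3), $V_2$ is uniformly diffeomorphic to the connected sum of $V$ with copies of $S^2\times S^{n-2}$, formed in a standard way in these balls.

Surgery on the spheres $S^2\times\{\rm pt\}$ turns $V_2$ into $V$. It has codimension $n-2\geq3$. A last application of Lemma \ref{lem-uniform}(5) gives a uniform psc metric on $V$.
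\end{proof}

\end{document}
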